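\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\prob}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\inj}{inj}

\begin{document}
\title{On hubs, cliques and the upper tail of subgraph counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ count the copies of a fixed graph $H$ in $\G(n,p)$. We show that, for every $H$ and $p$, an asymptotically best way to raise the expectation of $X$ by planting $m\gg n$ edges is to plant a clique and a hub. To this end we determine the maximum density of every graph at every edge density, which proves a conjecture of Day and Sarkar, and we describe all extremal graphons. In contrast, the upper tail minimizers for trees in $\G(n,1/2)$ can require arbitrarily many blocks.
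\end{abstract}
\maketitle

\section{Introduction}

Fix a graph $H$ on $v$ vertices and denote by $X=X^H_{n,p}$ the number of its copies in the binomial random graph $\G(n,p)$. For a graph $G$ on $[n]$, let $\mu_G$ be the expected number of copies of $H$ in $G\cup\G(n,p)$. We ask for the value of
\begin{equation}\label{eq:seed}
  \max\{\mu_G : e(G)\le m\}
\end{equation}
and for the graphs that attain it. This is the deterministic side of the upper tail problem: $\G(n,p)$ contains $G$ with probability $p^{e(G)}$, and given that it does, $X$ has mean $\mu_G$. See \cite{JOR,HMS} for its role in general and \cite[Section 1.1]{AS} for the case of stars.

Janson, Oleszkiewicz and Ruci\'nski \cite{JOR} found the order of magnitude of \eqref{eq:seed}. When $\mu_G/\E X$ is bounded and $n^{-1/\Delta(H)}\ll p\ll1$, the asymptotics follow from the work of Bhattacharya, Ganguly, Lubetzky and Zhao \cite{BGLZ}. Their optimal graphs are built from a clique and a \emph{hub}, that is, a set of vertices joined to everything.

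For larger deviations one meets a classical question of extremal graph theory. Indeed, at $p=0$ the quantity \eqref{eq:seed} is $N(n,m,H)$, the largest number of copies of $H$ in a graph with $n$ vertices and at most $m$ edges. Recall that a \emph{graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$, and put
\[
  t(H,W):=\int\prod_{ij\in E(H)}W(x_i,x_j)\,dx,\qquad e(W):=t(K_2,W).
\]
For $m\asymp n^2$, finding the asymptotics of $N(n,m,H)$ amounts to finding
\[
  M_H(\beta):=\max\{t(H,W): e(W)=\beta\},\qquad \beta\in[0,1].
\]

A clique is optimal if $H$ is complete, by the Kruskal--Katona theorem, and more generally if $H$ is spanned by disjoint edges and cycles \cite{Alon}. Ahlswede and Katona \cite{AK} showed in 1978 that for $K_{1,2}$ either a clique or a hub is optimal. The same was proved for the path with four edges by Nagy \cite{Nagy}, for stars with at most $30$ arms by Kenyon, Radin, Ren and Sadun \cite{KRRS}, and for all stars by Reiher and Wagner \cite{RW}.

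Nagy conjectured that this dichotomy holds for every $H$. Day and Sarkar \cite{DS} disproved it, and conjectured instead that a clique \emph{together with} a hub is always optimal. For general $H$ it is known that a clique is optimal when $\beta$ is close to $1$ \cite{GNPV}. Blekherman and Patel \cite{BP} showed that some limit of threshold graphs is optimal, with no bound on the number of its parts. To our knowledge, the asymptotic form of the Day--Sarkar conjecture as $\beta\to0$ was settled recently by Zeng \cite{Zeng}.

Our main result proves the conjecture for all graphs and all densities. For $0\le h\le c\le1$, let $W_{h,c}$ be the indicator of
\[
  \{(x,y):\min(x,y)\le h\ \text{ or }\ \max(x,y)\le c\},
\]
so that $e(W_{h,c})=c^2+2h(1-c)$. A \emph{positive functional} is a finite sum $T=\sum_F\alpha_F\,t(F,\cdot)$ with all $\alpha_F\ge0$. It \emph{involves} $F$ if $\alpha_F>0$. Two graphons are \emph{equivalent} if every graph has the same density in both.

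\begin{theorem}\label{thm:main}
Let $T$ be a positive functional and let $\beta\in[0,1]$.
\begin{enumerate}
\item[(a)] Among graphons of edge density $\beta$, the maximum of $T$ is attained by some $W_{h,c}$.
\item[(b)] If $T$ involves a graph of maximum degree at least two, then every maximizer is equivalent to some $W_{h,c}$.
\end{enumerate}
In particular, for every graph $H$ on $v$ vertices,
\begin{equation}\label{eq:formula}
  M_H(\beta)=\max_{\substack{0\le h\le c\le1\\ c^2+2h(1-c)=\beta}}\ \sum_{S}(1-c)^{|S|}\,h^{|\partial S|}\,c^{\,v-|S|-|\partial S|},
\end{equation}
where $S$ runs over the independent sets of $H$ and $\partial S$ is the neighbourhood of $S$.
\end{theorem}

The right-hand side of \eqref{eq:formula} is a maximization in one variable. The assumption in (b) is necessary, since the density of a matching depends only on $\beta$.

Because Theorem~\ref{thm:main} covers all positive functionals, it also answers \eqref{eq:seed}, uniformly in $p$. For integers $0\le a\le b\le n$, let $G_{a,b}$ be the graph on $[n]$ in which $[b]$ is a clique and $[a]$ is a hub.

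\begin{theorem}\label{thm:seed}
Let $H$ have $v$ vertices, let $p\in[0,1]$, and let $1\le\ell\le n$ be an integer. For every graph $G$ on $[n]$ there are $a\le b$ such that
\[
  e(G_{a,b})\le e(G)+(\ell+1)n\qquad\text{and}\qquad \mu_{G_{a,b}}\ge(1-v^2/\ell)\,\mu_G .
\]
Moreover, if $H$ is fixed and $n\ll m\le\binom n2$, then
\begin{equation}\label{eq:N}
  N(n,m,H)\sim n^vM_H(2m/n^2)/\aut(H).
\end{equation}
\end{theorem}

\begin{remark}
We make no claim about $m=O(n)$, where a hub has boundedly many vertices and rounding matters. Also, planting does not always give the true tail exponent. This happens for stars when $p\lesssim n^{-1/r}$ \cite{AS,BK}, and for other irregular graphs in \cite{CHMS}.
\end{remark}

\subsection{Localisation: comparison with constant $p$}
Let $X_{\max}$ be the number of copies of $H$ in $K_n$. For deviations of order $X_{\max}$ and $p\to0$, planting does give the exponent. Theorem~\ref{thm:main} then yields both the constant and the structure of the conditioned graph.

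\begin{theorem}\label{thm:tail}
Fix $H$ of maximum degree at least two and $\tau\in(0,1)$, and let $\beta$ be the unique solution of $M_H(\beta)=\tau$. If $0<p=p(n)\to0$, then
\[
  -\log\prob{X\ge\tau X_{\max}}\sim\tfrac12\beta n^2\log(1/p).
\]
Conditionally on $X\ge\tau X_{\max}$, with probability tending to one, $\G(n,p)$ differs in $o(n^2)$ pairs from a copy of some $G_{a,b}$.
\end{theorem}

For constant $p$ and $p^{e(H)}<\tau<1$, Chatterjee and Varadhan \cite{CV} showed that the same event is governed by the problem
\begin{equation}\label{eq:CV}
  \min\{\cI_p(W):t(H,W)\ge\tau\},\qquad
  \cI_p(W):=\iint W\log\frac Wp+(1-W)\log\frac{1-W}{1-p}.
\end{equation}
Lubetzky and Zhao \cite{LZ} determined when the minimizer is constant for regular $H$, and asked whether two blocks suffice otherwise; see \cite{LIKNY} for recent progress. The graphons $W_{h,c}$ have three blocks, so one might hope for some bound valid for all $H$. There is none.

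\begin{theorem}\label{thm:blocks}
For every $k$ there are a tree $H$ and $\tau\in(2^{-e(H)},1)$ such that, for $p=1/2$, no step graphon with at most $k$ blocks is a minimizer in \eqref{eq:CV}.
\end{theorem}

\subsection{Plan of the proof}
In Section~\ref{s:monotone} we show that maximizers are indicators of down-sets. This strengthens the result of \cite{BP} from some maximizer to every maximizer. In Section~\ref{s:stairs} we move the corners of a down-set while preserving its area. The scheme of shifting and then removing corners goes back to \cite{AK}, and was carried out for particular graphs in \cite{Nagy,KRRS,RW}. What makes it work in general is that each move has a parametrization, independent of the graph, in which \emph{all} densities are convex. For the corner next to the diagonal, this comes from a variance bound for the hard-core model, proved in Section~\ref{s:prelim}. The theorems are deduced in Sections~\ref{s:main}--\ref{s:blocks}.

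\section{Preliminaries}\label{s:prelim}

\subsection{Graphons}
We use the following facts from \cite{Lovasz}. A graphon defined on any standard probability space is equivalent to one on $[0,1]$. Every sequence of graphons has a subsequence that converges to a graphon, in the sense that all densities converge. In particular, the maxima above are attained. Densities are continuous in $L^1$. A graph $G$ on $[n]$ defines a step graphon $W_G$ with $\hom(F,G)=n^{v(F)}t(F,W_G)$. If graphs $G_n$ with growing vertex sets converge to a $\{0,1\}$-valued graphon $W$, then they can be labelled so that $W_{G_n}\to W$ in $L^1$.

If $H$ has an edge, then $M_H$ is strictly increasing, as one sees by replacing $W$ with $(1-\eta)W+\eta$. Multiplying $W$ by a constant gives
\begin{equation}\label{eq:scaling}
  M_H(\beta')\ge(\beta'/\beta)^{e(H)}M_H(\beta),\qquad 0\le\beta'<\beta\le1 .
\end{equation}
Since also $M_H(\beta)\le\beta$ and $M_H(1)=1$, the function $M_H$ is an increasing homeomorphism of $[0,1]$.

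\subsection{A variance bound for independent sets}
For a graph $G$ let $P_G(z):=\sum_Sz^{|S|}$, the sum being over independent sets. The counting step in the next proof is that of the Moon--Moser inequality \cite{MM}. Related lower bounds on the variance are studied in \cite{DST}.

\begin{lemma}\label{lem:var}
Let $G$ have $r\ge1$ vertices and let $z>0$. Choose an independent set $S$ with probability $z^{|S|}/P_G(z)$. Then the mean $m$ and the variance $\sigma^2$ of $|S|$ satisfy $m^2\le rz\sigma^2$.
\end{lemma}

\begin{proof}
Let $U(S)$ be the set of vertices $u\notin S$ for which $S\cup\{u\}$ is independent. Put $Y:=|S|$ and $A:=z|U(S)|$. For every function $f$ on independent sets,
\begin{equation}\label{eq:swap}
  \E\sum_{u\in S}f(S\setminus\{u\})=\E[Af(S)] .
\end{equation}
Taking $f=1$ and $f(S)=|S|$ gives $\E A=m$ and $\E AY=\E Y^2-m$. Hence $\Cov(A,Y)=\sigma^2-m$.

A vertex outside $U(S)$ belongs to $U(S\setminus\{u\})$ for at most one $u\in S$, because it either equals $u$ or has $u$ as its only neighbour in $S$. Therefore
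\[
  \sum_{u\in S}|U(S\setminus\{u\})|\le Y|U(S)|+r-|U(S)| .
\]
By \eqref{eq:swap} with $f(S)=z|U(S)|$, this yields $\E A^2\le\E AY+rz-m$. In other words, $\Var A\le\sigma^2-2m+rz$. The Cauchy--Schwarz inequality now gives
\[
  (\sigma^2-m)^2\le\sigma^2(\sigma^2-2m+rz),
\]
which simplifies to $m^2\le rz\sigma^2$.
\end{proof}

\subsection{A convexity property of independence polynomials}
For $z>0$ define
\[
  g_G(z):=\frac{P_G(z)}{(1+2z)^{v(G)/2}},\qquad \theta(z):=\int_0^z\frac{s\,ds}{(1+2s)^2}.
\]
Note that $\theta$ is increasing and does not depend on $G$.

\begin{lemma}\label{lem:convex}
For every graph $G$, the function $g_G$ is convex in the variable $\theta$. It is strictly convex if $e(G)>v(G)/2$.
\end{lemma}

\begin{proof}
Let $r:=v(G)$, which we may assume to be positive. Put $\varphi:=\log g_G$ and $D:=z\frac{d}{dz}$. In the notation of Lemma~\ref{lem:var},
\[
  D\varphi=m-\frac{rz}{1+2z},\qquad D^2\varphi=\sigma^2-\frac{rz}{(1+2z)^2},\qquad
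  D\theta=\frac{z^2}{(1+2z)^2}.
\]
Since $D\log D\theta=2/(1+2z)$, Lemma~\ref{lem:var} gives
\begin{align*}
  (D\theta)^2\,\frac{d^2\varphi}{d\theta^2}
  &=D^2\varphi-\frac{2D\varphi}{1+2z}
  =\sigma^2-\frac{2m}{1+2z}+\frac{rz}{(1+2z)^2}\\
  &\ge\left(\frac m{\sqrt{rz}}-\frac{\sqrt{rz}}{1+2z}\right)^2\ge0 .
\end{align*}
Hence $d^2g_G/d\theta^2\ge g_G\,(d\varphi/d\theta)^2\ge0$.

The coefficients of $z^2$ in $P_G(z)$ and in $(1+2z)^{r/2}$ are $\binom r2-e(G)$ and $\binom r2-r/2$. So if $e(G)>r/2$, then the analytic function $\varphi$ is not constant. Its derivative then has isolated zeros, and the convexity is strict.
\end{proof}

\section{Reduction to monotone graphons}\label{s:monotone}

Call a graphon \emph{monotone} if it is $\{0,1\}$-valued and nonincreasing in each variable.

\begin{proposition}\label{prop:monotone}
Let $T$ be a positive functional involving a graph $H$ that contains an induced path $uwu'$. Let $0<\beta<1$, and let $W$ maximize $T$ among graphons of edge density $\beta$. Then $W$ is equivalent to a monotone graphon.
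\end{proposition}

\begin{proof}
We first describe an operation that, to first order, decreases no density. Let $U$ be a graphon with $e(U)=\beta$ and degree function $d(y):=\int U(x,y)\,dx$. To form $U^\delta$, multiply the underlying measure by $1-\delta$ and add a new copy of $[0,1]$ of mass $\delta$. Between a new point $s$ and an old point $y$, put the value $1$ if $s<d(y)$ and $0$ otherwise. Between two new points put the value $\beta$. Every old point keeps its degree, and $e(U^\delta)=\beta$.

Sorting the maps from $V(F)$ by the number of vertices sent to new points, we get
\begin{equation}\label{eq:gain}
  t(F,U^\delta)=t(F,U)+\delta\sum_{i\in V(F)}\Gamma_{F,i}(U)+O_F(\delta^2),
\end{equation}
where
\begin{equation}\label{eq:Gamma}
  \Gamma_{F,i}(U):=\int\Big[\min_{j\sim i}d(y_j)-\int\prod_{j\sim i}U(x,y_j)\,dx\Big]\prod_{jl\in E(F-i)}U(y_j,y_l)\,dy
\end{equation}
and the minimum over the empty set is $1$. The bracket is nonnegative.

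Take a large integer $L$, and put $U_0:=W$ and $U_{q+1}:=U_q^{1/L}$ for $0\le q<L$. Since $T(U_L)\le T(W)$, summing \eqref{eq:gain} gives
\begin{equation}\label{eq:small}
  \frac1L\sum_{q<L}\Gamma_{H,w}(U_q)=O(1/L).
\end{equation}

Let $\eta>0$ be so small that the set $A:=\{x\in[0,1]:d(x)>\eta\}$ of original points has Lebesgue measure greater than $4\eta$. In each $U_q$, the original measure is multiplied by $(1-1/L)^q\ge1/4$. Let $K$ be the set of all added points $s<\eta$, from all rounds. Each point of $K$ is joined with value $1$ to all of $A$, and so it has degree greater than $\eta$. Consequently, any two points of $K$ added in different rounds are joined with value $1$. For $q\ge L/2$ the set $K$ has mass at least $\eta(1-e^{-1/2})\ge\eta/3$, and each round contributes at most $1/L$ to it.

For $y,y'\in A$ define
\[
  \gamma(y,y'):=\min\Big\{\int_AW(x,y)\big(1-W(x,y')\big)\,dx,\ \int_AW(x,y')\big(1-W(x,y)\big)\,dx\Big\}.
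\]
In the integral $\Gamma_{H,w}(U_q)$, place $u$ and $u'$ at $y$ and $y'$. Place the other vertices of $H-w$ at points of $K$ from distinct rounds. As $uu'$ is not an edge, the last product in \eqref{eq:Gamma} equals $1$. If the neighbour $j_0$ of $w$ attains the minimum in \eqref{eq:Gamma}, then the bracket equals
\[
  \int U_q(x,y_{j_0})\Big(1-\prod_{j\sim w,\ j\ne j_0}U_q(x,y_j)\Big)dx .
\]
Restricting to $x\in A$ shows that this is at least $\gamma(y,y')/4$, whether $y_{j_0}$ is $y$, $y'$ or a point of $K$. Thus, for $q\ge L/2$,
\[
  \Gamma_{H,w}(U_q)\ge\frac1{64}\Big((\eta/3)^{v(H)-3}-O(1/L)\Big)\iint_{A\times A}\gamma .
\]
Letting $L\to\infty$ in \eqref{eq:small}, we find that $\gamma=0$ almost everywhere on $A\times A$.

Now let $\eta\to0$. For almost all $(y,y')$, one of the integrals $\int W(x,y)(1-W(x,y'))\,dx$ and $\int W(x,y')(1-W(x,y))\,dx$ vanishes. Their difference is $d(y)-d(y')$, so the first one vanishes whenever $d(y)\le d(y')$. Hence, for almost every $x$ and almost all $(y,y')$,
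\[
  W(x,y)>0\ \text{ and }\ W(x,y')<1\quad\text{imply}\quad d(y)>d(y').
\]
It follows that $W(x,\cdot)$ is almost everywhere the indicator of a set of measure $d(x)$, and that $d$ is strictly larger on this set than off it. That is, almost everywhere, $W(x,y)=1$ if the set $\{y':d(y')\ge d(y)\}$ has measure at most $d(x)$, and $W(x,y)=0$ otherwise. So $W(x,y)$ is a $\{0,1\}$-valued nondecreasing function of $d(x)$ and $d(y)$. Replacing $d$ by its nonincreasing rearrangement gives an equivalent graphon, which is monotone after a change on a null set.
\end{proof}

\section{Moving the corners}\label{s:stairs}

Up to a null set, a monotone graphon is the indicator of a closed symmetric down-set $\mathcal D\subseteq[0,1]^2$ containing $(0,1)$. The \emph{corners} are the points $(a,b)$ with $a\le b$ that are maximal in $\mathcal D$ in the coordinatewise order. Distinct corners differ in both coordinates, exactly one corner has $b=1$, and at most one has $a=b$. All the others satisfy $0<a<b<1$.

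If there are finitely many corners, we call the graphon a \emph{staircase}. We then list its corners as $(a_0,b_0),\dots,(a_k,b_k)$, where
\[
  0\le a_0<a_1<\dots<a_k\le b_k<\dots<b_1<b_0=1 .
\]
The set $\mathcal D$ is the union of the rectangles $[0,a_i]\times[0,b_i]$ and their reflections. Throughout this section, $T$ is a positive functional involving a graph $H$ of maximum degree at least two.

\subsection{Corners away from the diagonal}

\begin{lemma}\label{lem:corner}
Let $W$ be a staircase as above and let $1\le i\le k-1$. There is a staircase $W'$ with fewer corners such that $e(W')=e(W)$ and $T(W')>T(W)$. Every corner of $W$ with index outside $\{i-1,i,i+1\}$ is a corner of $W'$.
\end{lemma}

\begin{proof}
The intervals $I:=(a_{i-1},a_{i+1}]$ and $J:=(b_{i+1},b_{i-1}]$ are disjoint. For $x,y\in(0,1]$, let $W^{x,y}$ be obtained by moving the $i$th corner to
\[
  \big(a_{i-1}+x|I|,\ b_{i+1}+y|J|\big).
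\]
Then $W=W^{x_0,y_0}$ for some $x_0,y_0\in(0,1)$. The graphons $W^{x,y}$ agree outside $I\times J$ and $J\times I$, and $e(W^{x,y})$ depends only on the product $xy$.

In $W^{1,1}$, all points of $I$ have neighbourhood $[0,b_{i-1}]$, and all points of $J$ have neighbourhood $[0,a_{i+1}]$. Map the vertices of a graph $F$ to independent uniform points. Condition on which vertices land in $I$, which land in $J$, and on the positions of the remaining ones. This determines whether the map is a homomorphism to $W^{1,1}$. Suppose that it is. Let $r$ count the vertices in $I$ with a neighbour in $J$, and let $s$ count the vertices in $J$ with a neighbour in $I$. The map is a homomorphism to $W^{x,y}$ exactly when these $r+s$ vertices lie in the initial parts of $I$ and $J$ of relative lengths $x$ and $y$. This has conditional probability $x^ry^s$. Therefore
\[
  T(W^{x,y})=\sum_{r,s}c_{r,s}\,x^ry^s\qquad\text{with all }c_{r,s}\ge0 .
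\]
Sending a vertex of $H$ of degree $r\ge2$ to $J$, and all other vertices to $I$, shows that $c_{r,1}>0$.

Put $(x,y)=(x_0e^\xi,y_0e^{-\xi})$ for $\xi\in[\log y_0,-\log x_0]$. The edge density is constant in $\xi$, while $T$ is strictly convex. So at one of the two endpoints $T$ is larger than at $\xi=0$. At an endpoint we have $x=1$ or $y=1$, and the moved corner absorbs corner $i+1$ or corner $i-1$, respectively.
\end{proof}

\subsection{The corner next to the diagonal}

\begin{lemma}\label{lem:diagonal}
Let $W$ be a staircase with $k=1$ and $a_1<b_1$. There is a staircase $W'$ with $e(W')=e(W)$ and $T(W')>T(W)$.
\end{lemma}

\begin{proof}
Write $h:=a_0$, $x:=a_1-a_0$ and $z:=(b_1-a_1)/x$. Then
\[
  e(W)=2h-h^2+q,\qquad\text{where } q:=x^2(1+2z).
\]
We keep $h$ and $q$ fixed and vary $z$. This is possible in both directions, because $h<a_1<b_1<1$.

For a graph $F$ and $R\subseteq V(F)$, let $F_R$ be obtained from $F-R$ by deleting its isolated vertices, and let $i_R$ be their number. Consider the homomorphisms that send exactly the set $R$ to the hub $[0,h]$. The $i_R$ isolated vertices may go anywhere in $(h,1]$. The vertices of $F_R$ must go to $(h,b_1]$, and the only further constraint is that those in $(a_1,b_1]$ form an independent set. Hence
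\begin{align*}
  t(F,W)&=\sum_{R}h^{|R|}(1-h)^{i_R}\,x^{v(F_R)}P_{F_R}(z)\\
  &=\sum_Rh^{|R|}(1-h)^{i_R}\,q^{v(F_R)/2}\,g_{F_R}(z).
\end{align*}
By Lemma~\ref{lem:convex}, $T$ is a convex function of $\theta(z)$. The term with $F=H$ and $R=\emptyset$ has a positive coefficient. It is strictly convex, since $H_\emptyset$ has no isolated vertices and has a vertex of degree at least two. Thus $T$ has no local maximum in $z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:main}

We may assume that $0<\beta<1$. It suffices to prove (b). Indeed, (a) then follows by applying (b) to $T+\eps\,t(K_{1,2},\cdot)$ and letting $\eps\to0$. Formula \eqref{eq:formula} is the expansion of $t(H,W_{h,c})$ according to the set $S$ of vertices sent to $(c,1]$.

Let $W$ be a maximizer. Suppose first that every graph involved in $T$ is a disjoint union of cliques. Let $\lambda_i$ be the eigenvalues of $W$. For $r\ge3$,
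\[
  t(K_r,W)\le t(C_r,W)=\sum_i\lambda_i^r\le\Big(\sum_i\lambda_i^2\Big)^{r/2}=\|W\|_2^r\le\beta^{r/2}.
\]
So $W_{0,\sqrt\beta}$ maximizes every term of $T$, and equality must hold above for some $r\ge3$. Then $W$ has rank one and is $\{0,1\}$-valued, so it is equivalent to $W_{0,\sqrt\beta}$.

Otherwise $T$ involves a graph with an induced path on three vertices. By Proposition~\ref{prop:monotone} we may assume that $W$ is monotone. We distinguish whether (i) $W$ is a staircase or (ii) $W$ has infinitely many corners.

\textbf{Case (i).} Lemma~\ref{lem:corner} gives $k\le1$. If $k=0$, then $W=W_{a_0,a_0}$ almost everywhere. If $k=1$, then $a_1=b_1$ by Lemma~\ref{lem:diagonal}, and $W=W_{a_0,a_1}$ almost everywhere.

\textbf{Case (ii).} We derive a contradiction. Choose three corners with $0<a<b<1$ and call them \emph{marked}. Fix a sequence that is dense in the set of corners. Let $W_j$ be the staircase whose corners are the first $j$ terms of this sequence, the marked corners, and the corner with $b=1$. Every interior point of $\mathcal D$ lies strictly below some maximal point in both coordinates, and the boundary of a down-set is null. Hence $W_j\to W$ in $L^1$.

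Starting from $W_j$, as long as there are three consecutive unmarked corners, apply Lemma~\ref{lem:corner} to the middle one. We end with a staircase $W_j'$ that has at most $11$ corners, including the marked ones, and satisfies $e(W'_j)=e(W_j)$ and $T(W'_j)\ge T(W_j)$. Along a subsequence the corners converge, so $W_j'$ tends in $L^1$ to a staircase $W'$. This staircase is again a maximizer. By Case~(i), $W'=W_{h,c}$ almost everywhere, for some $h$ and $c$.

Let $(a,b)$ be a marked corner. Then $W'=1$ almost everywhere on $[0,a]\times[0,b]$, which forces $a\le h$ or $b\le c$. Also $W'=0$ almost everywhere on $(a,1]\times(b,1]$, which forces $a\ge h$ and $b\ge c$. So every marked corner has $a=h$ or $b=c$. This is impossible for three points that pairwise differ in both coordinates. \qed

\section{Proofs of Theorems~\ref{thm:seed} and~\ref{thm:tail}}\label{s:tail}

Write $\inj(F,G)$ for the number of injective homomorphisms from $F$ to $G$. We first turn $W_{h,c}$ into a graph. Given $h\le c$ and $1\le\ell\le n$, put $a:=\max\{\lceil hn\rceil,\ell\}$ and $b:=\max\{\lceil cn\rceil,a\}$. Then $W_{a/n,b/n}\ge W_{h,c}$, and the two differ on a set of area at most $2(\ell+1)/n$. Hence
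\begin{equation}\label{eq:edges}
  e(G_{a,b})\le\tfrac12n^2e(W_{h,c})+(\ell+1)n .
\end{equation}

The graphon $W_{a/n,b/n}$ represents $G_{a,b}$ with a loop added at each vertex of $[b]$. Take a uniformly random homomorphism from a graph $F$ on $v$ vertices to this looped graph. Given the images of all other vertices, the image of any one vertex is uniform on a set containing $[a]$. So two given vertices collide with probability at most $1/\ell$, and
\begin{equation}\label{eq:inj}
  \inj(F,G_{a,b})\ge(1-v^2/\ell)\,n^v\,t(F,W_{h,c}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:seed}]
For each spanning subgraph $F$ of $H$, put $\alpha_F:=p^{e(H)-e(F)}(1-p)^{e(F)}$, and let $T:=\sum_F\alpha_F\,t(F,\cdot)$. Then
\[
  \aut(H)\,\mu_G=\sum_F\alpha_F\inj(F,G)\le n^vT(W_G).
\]
By Theorem~\ref{thm:main}, we have $T(W_G)\le T(W_{h,c})$ for some $W_{h,c}$ of edge density $2e(G)/n^2$. The first claim now follows from \eqref{eq:edges} and \eqref{eq:inj}.

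The upper bound in \eqref{eq:N} holds because $\inj(H,G)\le n^vt(H,W_G)$ and $M_H$ is nondecreasing. For the lower bound, choose $1\ll\ell\ll m/n$ and put $m':=m-(\ell+1)n\sim m$. Apply \eqref{eq:edges} and \eqref{eq:inj} to a graphon $W_{h,c}$ attaining $M_H(2m'/n^2)$, and then use \eqref{eq:scaling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Let $\mathcal A$ be the event $X\ge\tau X_{\max}$, and let $\eps>0$ be small and fixed. By \eqref{eq:N}, for large $n$ some graph with at most $(\beta+\eps)n^2/2$ edges has at least $\tau X_{\max}$ copies of $H$. Hence $\prob{\mathcal A}\ge p^{(\beta+\eps)n^2/2}$.

Conversely, on $\mathcal A$ the density of $H$ is at least $\tau-o(1)$, and so there are at least $(\beta-o(1))n^2/2$ edges. For any constant $x>0$, the probability of having at least $xn^2/2$ edges is at most
\[
  2^{n^2}p^{xn^2/2}=p^{(x-o(1))n^2/2}.
\]
This proves the asymptotic formula. It also shows that, conditionally on $\mathcal A$, there are $(\beta+o(1))n^2/2$ edges with probability tending to one.

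Consider any sequence of graphs in $\mathcal A$ with $(\beta+o(1))n^2/2$ edges. Each of its subsequential limits has edge density $\beta$ and $H$-density at least $M_H(\beta)$. By Theorem~\ref{thm:main}(b), such a limit is equivalent to some $W_{h,c}$. As $W_{h,c}$ is $\{0,1\}$-valued, the convergence holds in $L^1$ after relabelling. This gives the last claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:blocks}}\label{s:blocks}

We use a tree made of large stars of many sizes. The graphon will be close to $1$, and the problem will reduce to one about the degree distribution of its complement.

For a boundedly supported law $\pi$ on $[0,\infty)$ with mean one, put
\[
  Z_\pi(s):=\int e^{-sx}\,d\pi(x),\qquad E(\pi):=\int x\log x\,d\pi(x)\ge0 .
\]
Then $e^{-s}\le Z_\pi(s)\le1$ for $s\ge0$, and $\log Z_\pi$ is $1$-Lipschitz. Integrating the identity $x\log x=\int_0^\infty(e^{-sx}-1+x(1-e^{-s}))s^{-2}ds$ gives
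\begin{equation}\label{eq:E}
  E(\pi)=\int_0^\infty\big(Z_\pi(s)-e^{-s}\big)s^{-2}\,ds .
\end{equation}
Let $\pi_*$ have mass $1/2$ at $0$ and mass $1/2$ spread uniformly on $[1,3]$. Write $Z_*:=Z_{\pi_*}$.

\begin{lemma}\label{lem:gap}
There are $\gamma>0$ and finitely many positive rationals $s_j,\lambda_j$ such that every law $\pi$ with mean one and at most $k$ support points satisfies
\begin{equation}\label{eq:gap}
  2E(\pi)-2E(\pi_*)-\sum_j\lambda_j\log\frac{Z_\pi(s_j)}{Z_*(s_j)}\ge\gamma .
\end{equation}
\end{lemma}

\begin{proof}
The function $R_\pi:=Z_\pi-Z_*-Z_*\log(Z_\pi/Z_*)$ is nonnegative and vanishes only where $Z_\pi=Z_*$. The laws in question form a tight family. Their weak limits have at most $k$ support points, so the Laplace transform of such a limit cannot agree with $Z_*$ on $[1,2]$. Hence $\gamma_0:=\inf_\pi\int_1^2R_\pi(s)s^{-2}ds$ is positive.

Let $B:=[\eta,1/\eta]$ with $\eta<1/2$. By \eqref{eq:E} and the bound $Z_\pi(s)\ge e^{-s}$,
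\[
  2E(\pi)-2E(\pi_*)-\int_B\frac{2Z_*}{s^2}\log\frac{Z_\pi}{Z_*}\,ds
  \ge2\gamma_0-2\int_{(0,\infty)\setminus B}\frac{Z_*(s)-e^{-s}}{s^2}\,ds .
\]
For small $\eta$ the right-hand side is at least $\gamma_0$. The functions $\log(Z_\pi/Z_*)$ are uniformly bounded and uniformly Lipschitz on $B$. So the integral over $B$ can be replaced by one Riemann sum with rational nodes and weights, with error at most $\gamma_0/2$ for all $\pi$.
\end{proof}

Fix an integer $L\ge1/\gamma$ such that every $L\lambda_j$ is an integer. Let $N$ be a large integer such that every $s_jN$ is an integer. Below, asymptotics refer to $N\to\infty$. Let $F$ be the forest consisting of $L\lambda_j$ stars with $s_jN$ arms for each $j$, together with $m:=\lfloor LN\log N\rfloor$ isolated edges. Obtain the tree $H$ by joining a new vertex to one vertex of each component of $F$.

Let $f_*:[0,1]\to[0,3]$ have law $\pi_*$, and put
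\[
  W_*(x,y):=1-f_*(x)f_*(y)/N,\qquad \tau:=t(H,W_*).
\]
Then $2^{-e(H)}<\tau<1$. Placing the new vertex in the set $\{f_*=0\}$ shows that $\tau\ge t(F,W_*)/2$. Therefore
\begin{equation}\label{eq:tau}
  \log\tau\ge L\sum_j\lambda_j\log Z_*(s_j)-m/N-\log2-o(1).
\end{equation}

Suppose that a step graphon $W$ with at most $k$ blocks is a minimizer. Then $t(H,W)\ge\tau$ and $\cI_{1/2}(W)\le\cI_{1/2}(W_*)$, and in particular $W$ is not almost everywhere $1$. Write
\[
  W=1-U/N,\qquad f(x):=\int U(x,y)\,dy,\qquad \rho:=\int f>0 .
\]
Let $\pi$ be the law of $f/\rho$, which has mean one and at most $k$ support points. From $t(H,W)\le t(F,W)$ and $1-x\le e^{-x}$ we get
\[
  \log t(H,W)\le L\sum_j\lambda_j\log Z_\pi(\rho s_j)-m\rho/N .
\]
Together with \eqref{eq:tau}, this gives
\begin{equation}\label{eq:one}
  \frac mN(\rho-1)\le L\sum_j\lambda_j\log\frac{Z_\pi(\rho s_j)}{Z_*(s_j)}+\log2+o(1).
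\end{equation}

Next we compare entropies. For $u\in[0,1]$ we have $(1-u)\log(1-u)\ge-u$, with equality up to $O(u^2)$. The relative entropy of $U$ with respect to $f(x)f(y)/\rho$ is nonnegative, so $\iint U\log U\ge2\rho E(\pi)+\rho\log\rho$. Hence
\begin{align*}
  N\big(\cI_{1/2}(W)-\log2\big)&\ge2\rho E(\pi)+\rho\log\rho-\rho(1+\log N),\\
  N\big(\cI_{1/2}(W_*)-\log2\big)&=2E(\pi_*)-(1+\log N)+o(1),
\end{align*}
and therefore
\begin{equation}\label{eq:two}
  2\rho E(\pi)+\rho\log\rho-2E(\pi_*)\le(\rho-1)(1+\log N)+o(1).
\end{equation}

The right-hand side of \eqref{eq:one} is bounded above, and the left-hand side of \eqref{eq:two} is bounded below. It follows that $\rho=1+O(1/\log N)$, and then \eqref{eq:two} gives $E(\pi)=O(1)$. Since $\log Z_\pi$ is $1$-Lipschitz, \eqref{eq:one} and \eqref{eq:two} combine to give
\[
  2E(\pi)-2E(\pi_*)\le(\rho-1)\log N+o(1)\le\sum_j\lambda_j\log\frac{Z_\pi(s_j)}{Z_*(s_j)}+\frac{\log2}L+o(1).
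\]
The error terms do not depend on $W$, and $(\log2)/L<\gamma$. For large $N$ this contradicts \eqref{eq:gap}. \qed

\end{document}
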